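# A Purifiable Folk Theorem for Anonymous Random Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under anonymous random matching, players change partners every period, cannot recognize one another, and see only their own matches. Deb, Sugaya and Wolitzky (2020) prove the folk theorem for these games using equilibria that rest on exact indifference. Whether it survives small private payoff shocks has remained open. We show that it does when the players observe a public randomization device. Every interior, feasible and strictly individually rational payoff is attained by a purifiable equilibrium if the players are patient. The equilibrium is ex post: each player would follow her strategy even if she learned the entire past of the community. When the threat is a pure action profile, the equilibrium is pure and its incentives are uniformly strict at every history. The result covers one population, two communities, and every matching process with a 2-connected graph. It requires no messages or records.

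**JEL Codes:** C72, C73, D82

## 1. Introduction

Much trade takes place between strangers. A buyer at a market may never meet the same seller twice, and may not recognize him if she does. A seller who cheats cannot be punished by his victim, and no one else knows that he has cheated. Repeated games with anonymous random matching study how much cooperation such a community can sustain. Players are paired at random in every period, and each of them sees only the action of her current partner.

Kandori (1992) and Ellison (1994) show that the prisoner's dilemma can be solved by contagion: a player who is cheated starts to cheat. Ellison uses a public randomization device to regulate the punishment, and also shows how to do without it. Contagion relies on the punishing action being dominant. Deb and González-Díaz (2019) extend it to a larger class of games between two communities by adding an initial phase of trust-building. They do not obtain all stage games or all payoffs.

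The general results take a different route. Deb (2020) proves a folk theorem when players can announce unverifiable names. Deb, Sugaya and Wolitzky (2020), henceforth DSW, prove it with no communication and no public randomization. Both use the block belief-free method of Hörner and Olszewski (2006). A player is kept exactly indifferent between rewarding and punishing, and she chooses between the two according to her private history.

Such indifference is fragile. Suppose, following Harsanyi (1973), that each player receives a small private payoff shock in every period. She then has a unique best reply almost surely, and she conditions on her history only if she has a reason to. Bhaskar, Mailath and Morris (2008) show that the belief-free equilibria of Ely and Välimäki (2002) typically cannot be purified with strategies of the same memory. Pęski (2012) shows that, under some forms of private monitoring, shocks reduce a large class of equilibria to static play. To our knowledge, no folk theorem for anonymous random matching with strict or purifiable incentives is known, with or without public randomization.

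This paper proves one. With a public randomization device, every payoff in the interior of the feasible and individually rational set is attained by a purifiable equilibrium. The admissible size of the shocks does not shrink as the players become patient. The equilibrium is also *ex post*, so it does not depend on what players believe about matches they have not seen. If the threat is pure, every deviation at every history is strictly unprofitable, by a margin that is independent of the discount factor. Unlike DSW, we need the public randomization device. It carries no information about past play.

The construction is built on rare *trials*. The public signal names a defendant and a claim about the past. The other players check the claim against their own memories and relay the result through their actions. The defendant can disturb the relay only to her own disadvantage. The witnesses comply because any single step of a trial can be the subject of a later, short trial.

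Several ingredients come from earlier work. We take from Hörner and Olszewski (2006) and DSW the idea that each player's continuation payoff is controlled by one other player, subject to a sign constraint. DSW also use mutual minmaxing and the fact that the other players jointly know each player's history. Miyagawa, Miyahara and Sekiguchi (2008) use rare, publicly drawn examinations in games with costly observation. Bhaskar, Mailath and Morris (2008) purify by adjusting continuation payoffs under perfect monitoring. Auditing a long procedure by sampling one step is familiar from probabilistic proof checking (Babai et al., 1991). Players check one another through public messages in Ben-Porath and Kahneman (1996), and McLean, Obara and Postlewaite (2023) obtain uniformly strict equilibria with such messages. Our players have none.

Section 2 illustrates a trial. Section 3 sets up the model. Section 4 states the results and constructs the equilibrium. Section 5 concludes. All proofs are in the Appendix.

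## 2. A Simple Example

Four traders are paired uniformly at random in every period to play a prisoner's dilemma. Each of them either works (action 0) or shirks (action 1).

### 2.1. Contagion

The contagion rule tells a trader to work until she or one of her partners has shirked. Consider a history at which trader 1 has seen only work, while the other three have all been infected. The rule tells her to work, although shirking is strictly better. She follows the rule only because she does not believe that this history has occurred. Contagion is therefore not an ex post equilibrium.

### 2.2. A hearing

Suppose that in some period trader 1 shirked against trader 3 and everyone else worked.

| Trader | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| Own action | 1 | 0 | 0 | 0 |
| Partner's action | 0 | 0 | 1 | 0 |

None of traders 2, 3 and 4 knows who shirked. Their three columns together, however, determine the first.

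Now let the public signal select this table as a claim against trader 1. In the next period, trader 2 plays 1 if her column is correct. In the period after, trader 3 plays 1 if her column is correct and she has just observed a 1. Trader 4 then does the same. Finally, trader 2 plays 1 if she has just observed a 1, and we call this action a conviction. Everyone plays 0 at all other times.

A false claim never leads to a conviction. A true claim does so with probability $(1/3)^3$, and repetition brings this probability close to one. Trader 1 can add 1's to the relay but cannot remove any, so she cannot help her case.

### 2.3. Discussion

Two problems remain. First, a conviction must lower the defendant's payoff without affecting the payoffs of the witnesses. Second, the witnesses must be willing to take actions that may be costly in the short run. The second problem seems to lead to ever longer trials about earlier trials. It does not, because a witness's prescribed action depends on only two earlier periods. A violation can always be established by a claim about three periods.

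## 3. The Matching Game

There is a set $I$ of $N\ge 4$ players, where $N$ is even. Player $i$ has a finite action set $A_i$ with at least two elements. We label two of them 0 and 1, with the same labels for all players.

### 3.1. Matching and observation

In each period $t=1,2,\dots$, all players first observe a public signal, drawn uniformly from $[0,1]$. They then choose actions simultaneously and are partitioned into pairs. The signals and matchings are independent of one another, of the actions, and across periods. The matching has the same distribution in every period.

Let $p_{ij}$ be the probability that $i$ meets $j$. Let $\Gamma$ be the graph with an edge $ij$ whenever $p_{ij}>0$, and let $p$ be the smallest positive $p_{ij}$. We maintain the following assumption.

**(Connectedness)** The graph $\Gamma$ is connected, and it remains connected after any one player is removed.

Player $i$ observes her partner's action $y_i^t$ but not his identity. We call $(a_i^t,y_i^t)$ her *experience* in period $t$. An *outcome* is a profile of experiences generated by some action profile and some possible matching. Let $Y$ be the finite set of outcomes. The following observation is also used by DSW.

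**Lemma 1.** *If two outcomes give the same experience to every player other than $i$, then they are equal.*

### 3.2. Payoffs

Player $i$ receives $g_i(a_i,y_i)$, where $|g_i|\le 1$ without loss of generality. Her expected stage payoff is
$$u_i(a)=\sum_{j\ne i}p_{ij}\,g_i(a_i,a_j).$$
Let $F\subset\mathbb R^N$ be the convex hull of the vectors $u(a)$. The common discount factor is $\delta$. *Equilibrium payoffs* are discounted averages. *Continuation payoffs* are discounted sums, not multiplied by $1-\delta$.

Two special cases are standard. With *one population*, matching is uniform and all players have the same action set $A$ and payoff function $g$. With *two communities* of equal size, matching is uniform across the communities, and members of the same community have the same actions and payoffs. Both satisfy Connectedness.

In these two cases, let $\underline v_i=\min_\beta\max_{a_i}g_i(a_i,\beta)$, where $\beta$ ranges over the mixed actions of a partner. The feasible and individually rational set is $F^*=\{v\in F:v_i\ge\underline v_i\text{ for all }i\}$.

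### 3.3. Strategies and ex post equilibrium

A *private history* of $i$ consists of her past experiences and the public signals up to the current one. A strategy maps private histories to mixed actions. A *complete history* also lists all past actions and matchings.

A strategy profile is an *ex post equilibrium* if, at every complete history, each player's continuation strategy is optimal among all strategies that may condition on complete histories. A pure ex post equilibrium is *uniformly strict*, with margin $\gamma>0$, if every one-shot deviation at every complete history lowers the deviator's continuation payoff by at least $\gamma$.

An ex post equilibrium is sequentially rational under any beliefs, so it is a sequential equilibrium when paired with any consistent beliefs. It remains an equilibrium if players acquire further information about the past.

The concept is a version of belief-free equilibrium (Ely, Hörner and Olszewski, 2005). When monitoring has full support, a belief-free player whose action varies with her private history must be indifferent. Here she need not be, because her opponents' histories determine her own by Lemma 1.

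### 3.4. Disturbed games

In a *disturbed game*, player $i$ privately observes a shock $z_i^t\in\mathbb R^{A_i}$ before she acts, and $z_i^t(a_i^t)$ is added to her payoff. Shocks are independent across players and periods, and independent of the signals and matchings. The shock of player $i$ has the same density in every period. The disturbance has *size* $\varepsilon$ if all shocks lie in $[-\varepsilon,\varepsilon]^{A_i}$.

A player's action may now depend on her current shock, and complete histories include past shocks. An ex post equilibrium of a disturbed game is *essentially strict* if, at every complete history, each player has a unique best action for almost every current shock.

An ex post equilibrium $\sigma$ of the undisturbed game is *purifiable* if the following holds for every sequence of disturbances whose sizes converge to zero. For large $n$, the $n$th disturbed game has an essentially strict ex post equilibrium $\sigma^n$. Moreover, for almost every sequence of public signals, the action distribution under $\sigma^n$ converges to that under $\sigma$ at every private history.

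## 4. The Folk Theorem

Section 4.1 states the main result. Sections 4.2 and 4.3 construct the equilibrium. Section 4.4 considers unbounded shocks.

### 4.1. Main result

**Theorem 2.** *Let $\alpha$ be a profile of independent mixed actions. Let $v$ be an interior point of $F$ such that*
$$v_i>\max_{a_i\in A_i}u_i(a_i,\alpha_{-i})\qquad\text{for all }i.$$
*There exist $\bar\delta<1$, $\bar\varepsilon>0$ and $\gamma>0$ such that the following hold for every $\delta\in(\bar\delta,1)$.*

1. *The game has a purifiable ex post equilibrium with payoff $v$.*
2. *If $\alpha$ is pure, this equilibrium is pure and uniformly strict with margin $\gamma$.*
3. *Every disturbed game of size at most $\bar\varepsilon$ has an essentially strict ex post equilibrium with payoff $v$.*

In the standard models, a single profile $\alpha$ holds all players to their minmax payoffs. The theorem then gives the full folk theorem.

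**Corollary 3.** *Suppose there is one population or there are two communities. Every Nash equilibrium payoff lies in $F^*$. Every interior point $v$ of $F^*$ is the payoff of a purifiable ex post equilibrium for all $\delta$ close enough to one. The equilibrium can be taken pure and uniformly strict if the minmaxing actions are pure. With one population, it can also be taken pure and uniformly strict if $v_i>\underline v_i+(|A|+2)/(N-1)$ for all $i$.*

For the rest of the paper, fix $v$ and $\alpha$ as in Theorem 2. Choose $\eta>0$ such that
$$v+[-4\eta,4\eta]^N\subset F,\qquad \max_{a_i}u_i(a_i,\alpha_{-i})\le v_i-3\eta\quad\text{for all }i.$$

### 4.2. Blocks

Play is divided into *blocks* and *trials*. The type and length of each phase are determined by the public signals. A player *conforms* if she follows the rules described below.

Each player $i$ is assigned a neighbor $\kappa(i)$ in $\Gamma$, called her *keeper*. Player $i$ has a *status* $x_i\in\{0,1\}$. It equals 1 if and only if her keeper played action 1 in the last period of $i$'s most recent trial. The keeper therefore knows it.

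The first public signal draws the initial statuses as independent fair coins, and play begins with a block. To treat this case like the others, we add one fictitious past period for each $i$ and regard it as her most recent trial. In that period the keeper played $x_i$, everyone else played 0, and the matching was a fixed one.

We will arrange that the continuation payoff of player $i$ at the start of any block is
$$w_i(x_i)=\frac{v_i+\eta(1-2x_i)}{1-\delta}.$$
It depends on her own status only. Let $D=w_i(0)-w_i(1)=2\eta/(1-\delta)$ be the cost of a conviction.

The first step ignores incentives. It finds behavior that serves a player with status 0 well and holds down a player with status 1.

**Lemma 4.** *There exist $T\ge4/\eta$ and a profile $s$ of $T$-period strategies with the following properties. The strategy $s_i$ depends only on the statuses that $i$ keeps and on her experiences within the block. At every history it prescribes either a pure action or $\alpha_i$. For every $x$ and $i$, if the other players follow $s$, then:*

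1. *If $x_i=0$, every strategy of $i$ that uses only actions in the support of $s_i$ gives her an expected total payoff of at least $T(v_i+2\eta)$.*
2. *If $x_i=1$, every strategy of $i$ gives her an expected total payoff of at most $T(v_i-2\eta)$.*

*In both statements, the strategy of $i$ may condition on complete histories.*

In every block, the players follow $s$. The *record* of a block lists the outcomes of $T+N$ periods: the $T$ periods of the block and, for each player, the last period of her most recent trial. Let $\mathcal R=Y^{T+N}$. A record $r\in\mathcal R$ determines the statuses $x$ during the block.

The second step finds adjustments to continuation payoffs that make $s$ optimal. Set $\gamma=\eta/4$ and $\bar\varepsilon=\gamma/8$.

**Lemma 5.** *There exist $\Pi$ and $\delta_0<1$ with the following property. Let $\delta>\delta_0$, and let there be no disturbance or one of size at most $\bar\varepsilon$. Then there are functions $\pi_i:\mathcal R\to\mathbb R$ such that*
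$$-\Pi\le\pi_i(r)\le-1\ \text{ if }x_i=0,\qquad 1\le\pi_i(r)\le\Pi\ \text{ if }x_i=1. \tag{1}$$
*If the continuation payoff of each player $i$ at the end of the block is $w_i(x_i)+\pi_i(r)$, then:*

1. *Without shocks, $s_i$ is optimal at every complete history in the block, and every action outside its support loses at least $\gamma$.*
2. *With shocks, the optimal action is almost surely unique. It depends only on the player's private history and current shock, and its distribution is the one prescribed by $s_i$.*
3. *The continuation payoff of $i$ at the start of the block is $w_i(x_i)$.*

*For fixed $\delta$, the functions $\pi_i$ converge to those of the undisturbed game as the size of the disturbance converges to zero.*

No player knows the record. The purpose of trials is to deliver the adjustments $\pi_i(r)$ nonetheless.

### 4.3. Trials

A *file* is a list of $n$ past periods, and a *claim* about it is an element of $Y^n$. The claim is *true* if it lists the actual outcomes of these periods.

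For each $i$, fix a closed walk $l_0,l_1,\dots,l_m=l_0$ in $\Gamma$ that starts at $\kappa(i)$, avoids $i$, and visits every other player. Such a walk exists by Connectedness. Let $q_i=\prod_{e=0}^{m-1}p_{l_el_{e+1}}>0$.

A trial of a *defendant* $i$ is specified by a file and a list of claims, both public. It opens with a *verdict period* in which everyone plays 0. Each claim on the list then receives a *hearing*, which has two parts.

**(Testimony)** For each period of the file in turn, the witnesses $l_0,\dots,l_{m-1}$ take one step each, and each step lasts one period. The witness plays 1 if her experience in that period of the file agrees with the claim and she observed action 1 in the preceding step. The second condition is dropped in the first step of the hearing. Otherwise she plays 0. All other players play 0.

**(Verdict)** In one further verdict period, the keeper plays 1 if she observed action 1 in the last step of the testimony, or if she played 1 in the previous verdict period of this trial. Otherwise she plays 0. All other players play 0.

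Every trial thus ends with a verdict period, which sets the defendant's new status. Suppose everyone conforms during a hearing. If the claim is false, then by Lemma 1 it misstates the experience of some witness, and the keeper does not observe a 1 in the last step. If the claim is true, she observes a 1 with probability $q_i^n$.

There are two kinds of trials. They depend on an integer $L$, probabilities $\theta$ and $\theta'$, and a vector $\rho\in[0,1]^{I\times\mathcal R}$.

**(Major trials)** After a block, each player $i$ is chosen as defendant with probability $\theta$. With probability $1-N\theta$, a new block starts instead. The file consists of the $T+N$ periods in the record. The public signal supplies a further uniform variable $\omega$, and the list contains $L$ copies of each $r\in\mathcal R$ such that $\omega<\rho_i(r)$.

**(Minor trials)** In any period $t$ of a trial, the prescribed actions depend on experiences in at most two earlier periods. The *file of $t$* consists of $t$ and these periods, with $t$ repeated if necessary so that it has three entries. An *accusation* consists of a player $k$, a period $t$ of the trial, and a claim about the file of $t$ according to which $k$ did not conform in period $t$. After any trial, major or minor, each accusation is drawn with probability $\theta'$. If one is drawn, its claim is heard once in a trial of $k$. If none is drawn, a new block starts.

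Each period of a trial in which $k$ did not conform corresponds to exactly one true accusation against her. All other accusations against her are false.

**Lemma 6.** *Given $\Pi$, there exist $L$ and $\delta_1<1$ such that for every $\delta>\delta_1$ one can choose $\theta$ and $\theta'$ with the following property. Let there be no disturbance or one of size at most $\bar\varepsilon$, and let $\pi$ satisfy (1). Suppose that continuation payoffs at the start of the next block are given by $w$. Then there exists $\rho$ such that:*

1. *When everyone conforms in trials, the continuation payoff of $i$ at the end of a block with record $r$ is $w_i(x_i)+\pi_i(r)$.*
2. *At every complete history in a trial, and for every current shock, a one-shot deviation lowers the deviator's continuation payoff by at least 1.*

*For fixed $\delta$, if $\pi$ converges and the size of the disturbance converges to zero, then $\rho$ converges to the vector associated with the limit in the undisturbed game.*

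Both $\theta$ and $\theta'$ are of order $1-\delta$, while a conviction costs an amount of order $1/(1-\delta)$. Hence trials take almost no time on average, yet they provide incentives of the size needed in a single block.

### 4.4. Unbounded shocks

When shocks have full support, every action is sometimes taken and beliefs are determined by Bayes' rule. The uniformly strict equilibria survive in this case too.

**Proposition 7.** *Let $\alpha$ be pure, fix $\delta>\bar\delta$, and let $\sigma$ be the equilibrium in Theorem 2. For every $\xi>0$, there exists $\varepsilon>0$ with the following property. If each shock has a density with full support and $\mathbb E\|z_i\|_\infty\le\varepsilon$, then the disturbed game has a perfect Bayesian equilibrium in which, at every private history, each player takes the action prescribed by $\sigma$ with probability at least $1-\xi$.*

## 5. Conclusion

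The folk theorem for anonymous random matching does not depend on players resolving indifferences in a convenient way. With public randomization, it holds in equilibria that survive private payoff shocks and are independent of beliefs about the past. With pure threats, it holds with strict incentives at every history.

Our proof uses the public signal to agree on when a trial takes place and on what is claimed. We do not know whether a purifiable folk theorem holds without it. The proof also uses exact observation within a match, and the patience it requires grows rapidly with the size of the community.

## Appendix A. Proofs

### A.1. Proof of Lemma 1

Let $n(a,b)$ be the number of players whose experience is $(a,b)$. In every outcome, $n(a,b)=n(b,a)$ for $a\neq b$, and $n(a,a)$ is even. Now leave player $i$ out of the count. If her experience is $(a,b)$ with $a\ne b$, exactly one of these conditions fails, and it fails with $n(a,b)=n(b,a)-1$. If her experience is $(a,a)$, the only failure is that $n(a,a)$ is odd. The remaining experiences therefore determine hers. ∎

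### A.2. Proof of Lemma 4

For each $x$, the vector with coordinates $v_i+4\eta(1-2x_i)$ lies in $F$. Approximating it with rational weights, we obtain an integer $P$ and action profiles $a^1(x),\dots,a^P(x)$ such that
$$\frac1P\sum_{k=1}^Pu_i(a^k(x))\ \begin{cases}\ge v_i+3\eta&\text{if }x_i=0,\\ \le v_i-3\eta&\text{if }x_i=1.\end{cases}\tag{A.1}$$
Set $\tau=p\eta/16$ and fix an integer $J\ge16/\eta$. The integers $K_0$ and $K$ are chosen below.

*The strategies.* A *broadcast* lasts $K_0$ periods. Each player enters it flagged or unflagged. Flagged players play 1 and the others play 0. A player who observes a 1 is flagged for the rest of the broadcast.

The block opens with two broadcasts for each $j\in I$. In the first, $\kappa(j)$ enters flagged if $x_j=1$, and everyone else enters unflagged. Player $l$ sets her *estimate* $\hat x^l_j$ to 1 if she exits flagged, and to 0 otherwise. She enters the second broadcast flagged if and only if $\hat x_j^l=1$. If she enters it unflagged and exits flagged, she becomes *alarmed*. An alarmed player stays alarmed for the rest of the block.

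The opening is followed by $J$ *cycles*. A cycle consists of $P$ *segments* of $K$ periods each, and then one broadcast. In segment $k$, an alarmed player $l$ plays $\alpha_l$. An unalarmed player $l$ plays $a_l^k(\hat x^l)$ and runs a test. The test fails if, for some action $b$, the frequency with which she observes $b$ in the segment differs by more than $\tau$ from
$$\sum_jp_{lj}\mathbf 1\{a_j^k(\hat x^l)=b\}.$$
She enters the closing broadcast flagged if she is alarmed or if one of her tests in the cycle has failed. If she exits flagged, she is alarmed.

The number of broadcast periods is $T_0=(2N+J)K_0$, and $T=JPK+T_0$.

*A likely event.* Fix $i$ and a strategy of $i$ as in statement 1 or 2. In case 1, call all players *reliable*. In case 2, call all players except $i$ reliable. Reliable players conform in every broadcast and form a connected subgraph of $\Gamma$.

Say that a broadcast *fails* if some reliable player enters flagged and some reliable player exits unflagged. As long as the reliable players include both flagged and unflagged ones, two of opposite kinds are neighbors. The number of flagged reliable players then grows in the current period with probability at least $p$, whatever $i$ does. We can therefore choose $K_0$ so that some broadcast in the block fails with probability at most $\eta/16$.

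Conditional on the past and on the current actions, player $l$ observes $b$ with probability $\sum_jp_{lj}\mathbf 1\{a_j^t=b\}$. By the Azuma–Hoeffding inequality, the frequency of $b$ in a segment differs from the average of these probabilities by more than $\tau$ with probability at most $2e^{-\tau^2K/2}$. Choose $K$ so large that such a discrepancy occurs for some player, action and segment with probability at most $\eta/16$. Also take $K$ large enough that $T_0\le\eta T/8$ and $T\ge4/\eta$.

Let $\mathcal E$ be the event that no broadcast fails and no such discrepancy occurs. Then $\Pr(\mathcal E)\ge1-\eta/8$, uniformly over the strategies of $i$.

Write $\tilde u^t=u_i(a_i^t,s_{-i}(h^t))$, where $h^t$ is the history before period $t$. The expected total payoff of $i$ is $\mathbb E\sum_t\tilde u^t$. Note that $|\tilde u^t|\le1$ and $|v_i\pm3\eta|\le1$.

*Statement 1.* Player $i$ follows $s_i$ at least until she is alarmed, because $s_i$ is pure until then. On $\mathcal E$, all estimates are correct, all tests are passed, and no one is alarmed. By (A.1),
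$$\mathbb E\sum_t\tilde u^t\ge T(v_i+3\eta)-2T_0-2T\cdot\frac\eta8\ge T(v_i+2\eta).$$

*Statement 2.* We work on $\mathcal E$. The keeper of $i$ is reliable, so $\hat x_i^l=1$ for every reliable $l$. If two reliable players have different estimates of some $x_j$, the one with estimate 0 is alarmed in the second broadcast for $j$.

Call a cycle *quiet* if no reliable player is alarmed at its end. Call it *punitive* if all reliable players are alarmed at its start. If some reliable player is alarmed at the end of a cycle, all of them are alarmed at the end of the next. Hence at most two cycles are neither quiet nor punitive.

In the segments of a punitive cycle, $\tilde u^t\le\max_{a_i}u_i(a_i,\alpha_{-i})\le v_i-3\eta$.

In a quiet cycle, the reliable players share an estimate $\hat x$ with $\hat x_i=1$, play according to it, and pass their tests. Suppose that $i$ departs from $b=a_i^k(\hat x)$ in a fraction $f$ of segment $k$. The average probability that her neighbor $\kappa(i)$ observes $b$ then falls by at least $pf$. Since he passes his test and $\mathcal E$ holds, $pf\le2\tau$. By (A.1), the average of $\tilde u^t$ over the segments of the cycle is at most $v_i-3\eta+4\tau/p$.

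The two exceptional cycles contain at most $2T/J$ segment periods. Adding these, the broadcast periods and the complement of $\mathcal E$, we obtain
$$\mathbb E\sum_t\tilde u^t\le T(v_i-3\eta)+\frac{4\tau T}{p}+\frac{4T}{J}+2T_0+2T\cdot\frac\eta8\le T(v_i-2\eta).\qquad∎$$

### A.3. Proof of Lemma 5

Fix $i$, and let $\varepsilon\le\bar\varepsilon$ be the size of the disturbance. Without a disturbance, set $\varepsilon=0$ and $z=0$.

*Offsets.* We first find payoff offsets under which the shocks generate $\alpha_i$. This is the standard inversion of choice probabilities (Hotz and Miller, 1993), and we include the argument. Let $A'$ be the support of $\alpha_i$. When there are shocks, define on $\mathbb R^{A'}$
$$\Phi(\psi)=\mathbb E\max_{a\in A'}[\psi_a+z(a)]-\sum_{a\in A'}\alpha_i(a)\psi_a.$$
The function $\Phi$ is convex, and it is differentiable because ties have probability zero. It is unchanged when a constant is added to all coordinates. Moreover,
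$$\Phi(\psi)\ge\min_{a\in A'}\alpha_i(a)\cdot(\max\psi-\min\psi)-\varepsilon.$$
Hence it has a minimizer $\psi$ with $\min\psi=0$. The first-order condition says that each $a\in A'$ maximizes $\psi_a+z(a)$ with probability $\alpha_i(a)$. Since these probabilities are positive, $0\le\psi_a\le2\varepsilon$.

We use this $\psi$ at histories where $s_i$ prescribes $\alpha_i$. At all other histories, and when there are no shocks, we set $\psi=0$.

*Backward induction.* Let $h$ consist of $x$ and the outcomes so far in the block, and let $A_i(h)$ be the support of $s_i$ at $h$. Set $W=0$ at the end of the block. Given $W$ at the successors $h'$ of $h$, define
$$Q(h,a)=u_i(a,s_{-i}(h))+\delta\,\mathbb E[W(h')\mid h,a],$$
$$M(h)=\begin{cases}\min_{a\in A_i(h)}Q(h,a)-\gamma&\text{if }x_i=0,\\ \max_{a\in A_i}Q(h,a)+\gamma&\text{if }x_i=1,\end{cases}$$
$$d(h,a)=\begin{cases}M(h)+\psi_a-Q(h,a)&\text{if }a\in A_i(h),\\ \min\{0,\,M(h)-\gamma-Q(h,a)\}&\text{otherwise,}\end{cases}$$
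$$W(h)=M(h)+\mathbb E\max_{a\in A_i(h)}[\psi_a+z(a)].$$
Since $0\le\psi_a\le\gamma$, we have $d\le0$ if $x_i=0$ and $d\ge0$ if $x_i=1$.

Suppose that $i$ is paid $d(h,a)$ when she plays $a$ at $h$, and that her payoff from any successor $h'$ is $W(h')$. An action $a\in A_i(h)$ yields $M(h)+\psi_a+z(a)\ge M(h)-\varepsilon$. Any other action yields at most $M(h)-\gamma+\varepsilon$. It is therefore optimal to maximize $\psi_a+z(a)$ over $A_i(h)$, and the resulting payoff is $W(h)$. By induction, statements 1 and 2 hold in the game with the payments $d$.

*The adjustments.* Let $h^1=x$ be the initial history, and put
$$b(x)=(1-\delta^T)w_i(x_i)-W(h^1),\qquad \pi_i(r)=\delta^{-T}\Big[b(x)+\sum_{t=1}^T\delta^{t-1}d(h^t,a_i^t)\Big].$$
The right side is a function of the record. Receiving $w_i(x_i)+\pi_i(r)$ at the end of the block is equivalent to receiving the payments $d$ and a constant, so statements 1 and 2 hold. The payoff at the start of the block is $W(h^1)+b(x)+\delta^Tw_i(x_i)=w_i(x_i)$, which is statement 3.

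It remains to prove (1). Choose $\delta_0$ so that $2T(1-\delta^T)\le1$ for $\delta>\delta_0$. Discounting changes a sum of $T$ terms in $[-1,1]$ by at most $T(1-\delta^T)\le1/2$. Also, $\gamma+3\varepsilon\le\eta/2$.

If $x_i=0$, then $W(h)\ge\min_{a\in A_i(h)}Q(h,a)-\eta/2$ at every $h$. Iterating and applying statement 1 of Lemma 4 gives $W(h^1)\ge T(v_i+3\eta/2)-1/2$. Since $(1-\delta^T)w_i(0)\le T(v_i+\eta)+1/2$, we obtain $b(x)\le1-T\eta/2\le-1$.

If $x_i=1$, then $W(h)\le\max_aQ(h,a)+\eta/2$. Statement 2 of Lemma 4 gives $b(x)\ge1$ in the same way.

Together with the sign of $d$, this gives $\pi_i\le-1$ and $\pi_i\ge1$, respectively. The quantities $Q,M,d,W$ and $b$ are bounded by a constant that depends only on $T$, and $\delta^{-T}\le2$. This gives $\Pi$.

Finally, the recursion is continuous in the offsets and the expected shock terms, and both vanish as $\varepsilon\to0$. ∎

### A.4. Proof of Lemma 6

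*Constants.* Let $S=2(\Pi+1)$. Choose $L$ so that
$$\zeta_i:=(1-q_i^{T+N})^L\le\frac1{2S}\qquad\text{for all }i.$$
All trials then last at most $\Lambda$ periods, for some $\Lambda$ that does not depend on $\delta$ or $\rho$. Every trial gives rise to at most $B=N\Lambda|Y|^3$ accusations. Choose $S'$ so that $S'q_i^3\ge12\Lambda+3$ for all $i$, and let $C=6\Lambda+S'B$. Set
$$\theta=S/D,\qquad\theta'=S'/D.$$
Since $D\to\infty$ as $\delta\to1$, there exists $\delta_1$ such that for all $\delta>\delta_1$,
$$\theta'B\le\tfrac12,\qquad D(\theta'B)^2\le1,\qquad 8N\theta C|\mathcal R|\le1.\tag{A.2}$$
In particular, the drawing of major and minor trials is well defined.

*A payoff formula.* Consider a history at the start of a trial or within one. Suppose everyone conforms from then on, except possibly player $k$ in the current period. Let $\nu$ be the number of periods until the next block, and let $x_k^*$ be the status of $k$ at that time. Let $f_t$ be her payoff $t$ periods from now, including the shock. Her continuation payoff is
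$$\mathbb E\Big[\sum_{t<\nu}\delta^tf_t+\delta^\nu w_k(x_k^*)\Big]=\mathbb E\,w_k(x_k^*)+\mathbb E\sum_{t<\nu}\delta^t\big[f_t-(1-\delta)w_k(x_k^*)\big].$$
Each bracket in the last sum has absolute value at most 3. A trial is followed by another with probability at most $\theta'B\le1/2$, so $\mathbb E\nu\le2\Lambda$. The continuation payoff therefore equals
$$w_k(0)-D\Pr(x_k^*=1)+e,\qquad|e|\le6\Lambda.\tag{A.3}$$

*Statement 2.* Let $x_k'$ be the status of $k$ at the end of the current trial. Let $V_k$ be the number of periods of this trial in which she does not conform. Let $B_k\le B$ be the number of accusations against her, which depends only on the public description of the trial.

With probability $\theta'B_k$, the next phase is a minor trial of $k$. Exactly $V_k$ of the accusations are true. A true accusation leaves her with status 1 with probability $q_k^3$, and a false one leaves her with status 0. Any other phase leaves her status unchanged. Two or more further trials occur before the next block with probability at most $(\theta'B)^2$. Hence
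$$\Big|\Pr(x_k^*=1)-(1-\theta'B_k)\,\mathbb Ex_k'-\theta'q_k^3V_k\Big|\le(\theta'B)^2.\tag{A.4}$$

A one-shot deviation raises $V_k$ by exactly one. We claim that it does not lower $\mathbb Ex_k'$. If $k$ is not the defendant, the current trial does not affect her status.

Suppose $k$ is the defendant. She is then prescribed action 0 throughout the trial. Fix the current and future matchings. Her deviation can only enlarge the set of players who observe a 1 in the current period. It does not alter the file, which consists of periods before the trial. Every other rule in the trial is weakly increasing in having observed a 1 and in having played 1 in the previous verdict period. By induction, the set of players who play 1 in each later period of the trial can only grow. In particular, the final verdict can change only from 0 to 1. This proves the claim.

By (A.2)–(A.4), the deviation lowers her continuation payoff by at least
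$$D\theta'q_k^3-2D(\theta'B)^2-12\Lambda\ \ge\ S'q_k^3-2-12\Lambda\ \ge\ 1.$$
This holds for every $\rho$.

*Statement 1.* Consider a major trial of $j$ that follows a block with record $r$. Let $\mathcal C\subset\mathcal R$ be the set of claims on the list. The only true claim is $r$. Under conformity, the trial therefore ends with $x_j'=1$ with probability $(1-\zeta_j)\mathbf 1\{r\in\mathcal C\}$, and it leaves the other statuses unchanged.

A minor trial follows with probability at most $\theta'B$, and $D\theta'B=S'B$. By (A.3), the continuation payoff of player $i$ at the start of the major trial is
$$w_i(0)-D\,\mathbb Ex_i'+e_{ij}(r,\mathcal C),\qquad|e_{ij}(r,\mathcal C)|\le C.$$
Play until the next block depends on the past only through $r$, $j$ and $\mathcal C$. Hence $e_{ij}(r,\mathcal C)$ depends neither on the rest of the history nor on $\rho$.

Let $E_i(r,\rho)=\sum_j\mathbb E\,e_{ij}(r,\mathcal C)$, where in the $j$th term $\mathcal C=\{r':\omega<\rho_j(r')\}$. Then $|E_i|\le NC$. Two vectors $\rho$ and $\rho'$ produce different sets $\mathcal C$ with probability at most $|\mathcal R|\,\|\rho-\rho'\|_\infty$, so
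$$|E_i(r,\rho)-E_i(r,\rho')|\le2NC|\mathcal R|\,\|\rho-\rho'\|_\infty.\tag{A.5}$$

Averaging over the next phase and using $\theta D=S$, the continuation payoff of $i$ at the end of the block is
$$w_i(x_i)+S\big[x_i-(1-\zeta_i)\rho_i(r)\big]+\theta E_i(r,\rho).$$
It equals $w_i(x_i)+\pi_i(r)$ if and only if
$$\rho_i(r)=\frac1{1-\zeta_i}\Big[x_i-\frac{\pi_i(r)-\theta E_i(r,\rho)}S\Big].\tag{A.6}$$

By (A.2), $|\theta E_i|\le1/2$. By (1), the bracket in (A.6) lies in $[0,1/2]$ if $x_i=0$, and in $[1/2,\,1-1/(2S)]$ if $x_i=1$. In both cases it lies in $[0,1-\zeta_i]$. The right side of (A.6) thus maps $[0,1]^{I\times\mathcal R}$ into itself. By (A.2) and (A.5), it is a contraction with modulus at most $1/2$. Its unique fixed point is the required $\rho$.

Players conform in trials regardless of their shocks. A disturbance of size $\varepsilon$ therefore changes each $e_{ij}$ by at most $2\Lambda\varepsilon$. If $\pi$ converges and $\varepsilon\to0$, the contractions converge uniformly, and so do their fixed points. ∎

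### A.5. Proof of Theorem 2

Let $\bar\delta=\max\{\delta_0,\delta_1\}$ and fix $\delta>\bar\delta$. Consider the undisturbed game or a disturbed game of size at most $\bar\varepsilon$. Take $\pi$ from Lemma 5 and $\rho$ from Lemma 6.

In trials, the players follow the rules of Section 4.3. In blocks, they follow $s$, implemented through the shocks as in Lemma 5 when the game is disturbed. Every prescription depends only on the player's private history and current shock.

By statement 1 of Lemma 6 and statement 3 of Lemma 5, if continuation payoffs at the start of the next block are given by $w$, then so are those at the start of the current block. Let $\Delta<\infty$ be the supremum, over players and histories at which a block starts, of the distance between the actual continuation payoff and $w_i(x_i)$. The next block starts at least $T$ periods later, so $\Delta\le\delta^T\Delta$. Hence $\Delta=0$.

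The hypotheses on continuation payoffs in both lemmas are therefore satisfied, and no one-shot deviation is profitable at any complete history. Payoffs are bounded and discounted, so the one-shot deviation principle shows that the profile is an ex post equilibrium. The initial statuses are fair coins, so the equilibrium payoff of $i$ is $(1-\delta)[w_i(0)+w_i(1)]/2=v_i$.

With shocks, the equilibrium is essentially strict by statement 2 of each lemma. This proves part 3.

Without shocks and with $\alpha$ pure, all prescriptions are pure. A deviation loses at least $\gamma$ in a block and at least $1\ge\gamma$ in a trial. This proves part 2.

Finally, take disturbances whose sizes converge to zero. By the two lemmas, the associated vectors $\rho^n$ converge to the vector $\rho$ of the undisturbed game. Almost surely, no variable $\omega$ equals a coordinate of $\rho$. For any fixed period, the public signals up to that period then produce the same phases and lists under $\rho^n$ as under $\rho$, once $n$ is large. Given the phases and lists, the action distribution at every private history is the same in the two games. This proves part 1. ∎

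### A.6. Proof of Corollary 3

Given her private history, a player faces some distribution of her partner's action, and this distribution does not depend on her current action. By replying optimally in each period, she obtains at least $\underline v_i$. Every Nash equilibrium payoff therefore lies in $F^*$.

Let each player use a mixed action that minmaxes her potential partners. The resulting profile $\alpha$ satisfies $\max_{a_i}u_i(a_i,\alpha_{-i})=\underline v_i$ for all $i$. Theorem 2 then applies to every interior point of $F^*$, and its part 2 applies if these actions are pure.

With one population, let $\beta$ be a minmaxing mixed action. Choose a pure profile in which the number of players taking each action $a$ is within 1 of $N\beta(a)$. The distribution of actions among any player's opponents is within $(|A|+2)/(N-1)$ of $\beta$ in the $\ell^1$ norm. Since $|g|\le1$, her best reply earns at most $\underline v_i+(|A|+2)/(N-1)$. Apply Theorem 2 with this profile as $\alpha$. ∎

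### A.7. Proof of Proposition 7

We consider strategies that use the public signals only to identify phases and lists, as $\sigma$ does. If her opponents use such strategies, a player gains nothing from the remaining public information or from her past shocks. There are then finitely many private histories in each period.

Reducing $\xi$ if necessary, choose $\varepsilon\le\min\{1,\gamma\xi/4\}$ so that
$$\chi:=\frac{2N\xi}{(1-\delta)^2}+\frac{\varepsilon}{1-\delta}\le\frac\gamma4.$$
By full support, there exists $c>0$ such that, for each player and each action, the shock to that action exceeds all her other shocks by more than $4/(1-\delta)$ with probability at least $c$. Take $c\le\xi/\max_i|A_i|$.

Let $\mathcal B$ be the set of behavior profiles that, at every private history, assign probability at least $c$ to each action and at least $1-\xi$ to the action prescribed by $\sigma$. This set is nonempty, convex, and compact in the product topology.

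Given $\beta\in\mathcal B$, Bayes' rule determines beliefs at every feasible private history $h_i$. Let $Q_i(h_i,a;\beta)$ be the payoff from playing $a$ and continuing optimally, excluding the current shock. It is bounded in absolute value by $2/(1-\delta)$. It is continuous in $\beta$, being a uniform limit of continuous finite-horizon values. The best reply maximizes $Q_i(h_i,a;\beta)+z_i(a)$ and is almost surely unique. Its action probabilities are continuous in $\beta$ and are at least $c$.

Under $\beta_{-i}$, some opponent departs from $\sigma$ in a given period with probability at most $N\xi$. Hence, from any complete history, replacing $\beta_{-i}$ by $\sigma_{-i}$ and removing the shocks changes the payoff of any strategy of $i$ by at most
$$\sum_{t\ge0}\delta^t\,[2N\xi(t+1)+\varepsilon]=\chi.$$
Since $\sigma$ is ex post with margin $\gamma$, it follows under any beliefs that
$$Q_i(h_i,\sigma_i(h_i);\beta)-Q_i(h_i,a;\beta)\ge\gamma-2\chi\ge\gamma/2\qquad\text{for all }a\ne\sigma_i(h_i).$$
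The best reply departs from $\sigma_i$ only if $\|z_i\|_\infty\ge\gamma/4$. By Markov's inequality, this has probability at most $4\varepsilon/\gamma\le\xi$.

The best reply map is thus a continuous map from $\mathcal B$ to itself. By the Schauder–Tychonoff theorem it has a fixed point, which is the required equilibrium. ∎
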